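\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=0.92in,right=0.92in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sew}{\operatorname{Sew}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
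\numberwithin{equation}{section}

\begin{document}

\title{Lattice models for rational conformal field theories:\\ from insertions to transfer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article shows that every diagonal unitary rational conformal field theory is the scaling limit of a lattice model with finitely many states.
From a unitary strongly rational vertex operator algebra we construct a translation invariant vertex model with Hermitian transfer matrix, whose correlation functions on tori converge to those of the conformal field theory, for all fields up to a prescribed dimension.
The weights do not depend on the mesh.
As in Tener's work, a state inserted into the bulk of a surface gives a bounded, localized operator.
We use such operators to write the theory exactly as a network of Hilbert space tensors, and to construct a renormalization map which fixes this network and has compact derivative.
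The result applies to all WZW models, all unitary minimal models, and the Moonshine theory.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview and context}

Two-dimensional conformal field theories (CFTs) were introduced to describe critical lattice models, but they are usually constructed without any lattice, for example from vertex operator algebras (VOAs).
This leaves a basic problem: is a given rational CFT the scaling limit of some lattice model with finitely many states per site?
Versions for quantum spin chains were put forward by Jones \cite{Jones} and by Shokrian Zini and Wang \cite{ZW}.
The Euclidean version, which we consider here, motivates the work of Brehm and Runkel \cite{BR}.

Scaling limits have been established for particular models, such as the Ising model \cite{CHI}, dimers and their weak perturbations \cite{Kenyon,GMT}, and lattice fermions \cite{OS}.
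These proofs use exact solvability or proximity to a free field.
We know of no earlier result which applies to a general rational CFT.

The closest earlier work is \cite{BR}.
Brehm and Runkel cut a lattice of holes in a surface and decompose the CFT amplitude into a tensor network with infinite-dimensional edge spaces.
They recover the CFT as the holes shrink, and study finite truncations numerically.
Related networks appear in \cite{CCGH} and in Sopenko's construction of chiral lattice states \cite{Sop}.
K\"onig and Scholz \cite{KS} prove that correlation functions can be approximated by matrix products whose size grows with the accuracy.
The remaining difficulty is to fix the number of states once and for all, and then to control the truncation error at arbitrarily large distances.
That requires a rigorous renormalization group near a fixed point which is not Gaussian.
Kennedy and Rychkov \cite{KR} have begun such a program for tensor networks, starting from the high temperature fixed point.

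\subsection{Bounded insertions and invisible holes}

Our bounded amplitudes resemble the operators which Tener \cite{Tener} used to compare representations of VOAs and conformal nets.
A vertex operator $Y(v,z)$ is not bounded.
However, if the state $v$ is inserted into the bulk of an annulus, the resulting operator $BY(s^{L_0}v,z)A$ is bounded, jointly in $v$ and the incoming state, and it is localized by the geometry of the annulus.
Henriques and Tener \cite{HT26} have since constructed such operators for all conformal nets.

We use bounded insertions as the tiles of a lattice.
Join the plane to its mirror image by a tube at each vertex of a tiling, as in \cite{BR}, and cut the resulting surface along the doubled edges.
Each face becomes a sphere with holes, and gives a vector in a Hilbert tensor product.
The tubes disturb the theory, so we twist each one and average over the angle.
Averaging projects onto the vacuum, a device used for conformal nets in \cite{MTW,HT26}, and the holes become exactly invisible.
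It follows that any disc can be retiled without changing the network.

A local perturbation of the network is again a bounded insertion, so it has a Hilbert norm, and there is no large field problem.
Retiling away from the perturbations gives a renormalization map on polymer activities, in the style of Brydges and Yau \cite{BY}.
Its derivative is compact, so only finitely many parameters need to be tuned.
As in Symanzik's improvement program \cite{Sym}, we tune some irrelevant parameters as well.

\subsection{Main results}

A \emph{vertex model} consists of finite sets of labels for the horizontal and vertical edges of $\Z^2$, and a complex function $W$ of the four labels at a site.
Its partition function on $\Z^2/(p\Z\times q\Z)$ is the sum, over all labelings, of the product of the weights $W$.
This equals $\operatorname{Tr}\mathbb{T}_p^{\,q}$, where $\mathbb{T}_p$ is the row-to-row transfer matrix.
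We call the model \emph{Hermitian} if every $\mathbb{T}_p$ is Hermitian.
A \emph{local observable} is another function of the four labels.
To form an expectation, we substitute observables for $W$ at the given sites and divide by the partition function.

Let $V$ be a simple unitary strongly rational VOA with irreducible modules $M_i$.
The diagonal CFT of $V$ has state space $\bigoplus_i M_i\otimes\overline{M}_i$.
We define its correlation functions by Cardy's prescription in Section \ref{sec: correlators}.
For fields $a_j\otimes\overline{b}_j\in V\otimes\overline V$ on a torus they are the familiar
\[
\frac{\sum_i \tr_i(a_1,\dots,a_m)\,\overline{\tr_i(b_1,\dots,b_m)}}{\sum_i|\tr_i(1)|^2},
\]
where the $\tr_i$ are Zhu's trace functions.
Throughout the article $L=401$; the exact value is unimportant.

\begin{thmalpha}\label{thm: main}
Let $V$ be a simple unitary strongly rational VOA, and let $D,\sigma>0$.
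There are a Hermitian vertex model and, for each bulk field $\varphi$ of dimension at most $D$, a local observable $W_\varphi$, with the following property.
Let $\Lambda=p\Z\times q\Z$ with positive $p,q\in\Z[1/L]$, let $z_1,\dots,z_m\in\Z[1/L]^2$ be distinct modulo $\Lambda$, and let $\varphi_j$ have dimension $\Delta_j\le D$.
Then the partition function on $\Z^2/L^n\Lambda$ is non-zero for large $n$, and
\[
L^{n(\Delta_1+\dots+\Delta_m)}\Big\langle\prod_jW_{\varphi_j}(L^nz_j)\Big\rangle_{\Z^2/L^n\Lambda}
=\Big\langle\prod_j\varphi_j(z_j)\Big\rangle_{\C/\Lambda}+O(L^{-n\sigma}).
\]
\end{thmalpha}

The main ingredient is the following combination of Theorem \ref{thm: RG} and Proposition \ref{prop: eigen}.

\begin{thmalpha}
The diagonal CFT of $V$ is a fixed point of an analytic renormalization map on a Banach space of local perturbations, and the derivative of this map is compact.
Every bulk field of dimension $\Delta$ gives a localized eigenvector of the derivative with eigenvalue $L^{-\Delta}$.
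\end{thmalpha}

We point out what is not claimed.
The model depends on $D$ and $\sigma$, and the mesh tends to zero along powers of $L$.
The weights are complex numbers obtained from a fixed point theorem.
They define a reflection positive model, but not a probability measure.
We also do not show that $\mathbb{T}_p$ comes from a finite range Hamiltonian, so the anyonic chain conjecture of \cite{ZW} is not settled here.

\subsection{Structure of the article}

Section \ref{sec: prelim} collects the results on conformal blocks that we need.
In Section \ref{sec: networks} we construct the exact networks and prove that they can be retiled.
Section \ref{sec: RG} introduces the renormalization map.
In Section \ref{sec: finite} we construct and tune the finite models and prove Theorem \ref{thm: main}, and Section \ref{sec: examples} lists examples.

\section{Preliminaries}\label{sec: prelim}

\subsection{Unitary rational vertex operator algebras}

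We fix a simple unitary VOA $V$ which is rational and $C_2$-cofinite, with vacuum $\Omega$ and PCT operator $\Theta$.
Let $M_0=V,M_1,\dots$ be its finitely many irreducible modules, and write $M_{i'}$ for the contragredient of $M_i$.
By \cite{OAI}, every $M_i$ is unitary; this is our only use of that work.
We write $H_i$ for the Hilbert space completions and $H=H_0$.
The inner product identifies the conjugate module $\overline M_i$ with $M_{i'}$ \cite[\S2.1]{Tener}.
A \emph{bulk field} of dimension $\Delta$ is a vector in some $M_i\otimes\overline M_i$ of total weight $\Delta$.

The lowest weight $h_i$ of $M_i$ is rational \cite{DLM}.
It is positive for $i\ne0$, since a vector of weight zero in a unitary module is killed by $L_{-1}$ and generates a copy of $V$.
Fix a positive integer $\nu$ with all $\nu h_i\in\Z$, and give $\I=[-\pi\nu,\pi\nu]$ its normalized Lebesgue measure.
Then
\begin{equation}\label{eqn: average}
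\int_\I e^{\ii\theta L_0}\,d\theta \quad\text{is the projection of $\textstyle\bigoplus_iH_i$ onto $\C\Omega$.}
\end{equation}

Given a flat torus and an oriented homology basis $(\alpha,\beta)$, let $\tr_i^\alpha$ be Zhu's correlation function of vectors of $V$, with the trace taken over $M_i$ along the cut $\alpha$.
By \cite{Zhu}, $\tr_i^\alpha=\sum_jS_{ij}\tr_j^\beta$, where the right side uses the basis $(\beta,-\alpha)$.
The matrix $S$ is symmetric and unitary, and $S_{0i}=S_{0i'}\ne0$ \cite{Huang08,DLN}.
We put $s_i=S_{0i}/S_{00}$.

\subsection{Conformal blocks and sewing}

A \emph{marked surface} is a compact Riemann surface with finitely many disjoint holomorphically embedded closed unit discs, each labelled by a module.
We write $\cB(C)$ for its space of conformal blocks.
By propagation of vacua, discs labelled by $V$ may be added or removed freely.

Given two discs with coordinates $u,u'$ and an angle $\theta$, we may remove their interiors and identify the boundaries by $uu'=e^{\ii\theta}$.
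We call the resulting circle a \emph{seam}.
If the discs are labelled $M_i$ and $M_{i'}$, the sewing of a block $b$ is $\sum b(\dots,e^{\ii\theta L_0}m_k,m^k)$, summed over dual homogeneous bases.

\begin{Theorem}[{\cite{DGT}, \cite{Gui24}; see \cite[Thm. 3.8]{Gui23}}]\label{thm: sewing}
Let $C_\theta$ be obtained from $C$ by sewing $k$ pairs of discs with angles $\theta\in\mathbb{R}^k$.
The sewing series converge absolutely, and define an isomorphism
\[
\Sew_\theta:\bigoplus_{i_1,\dots,i_k}\cB(C;M_{i_1},M_{i_1'},\dots,M_{i_k},M_{i_k'})\longrightarrow\cB(C_\theta).
\]
\end{Theorem}

Thus pairs may be sewn in any order, and a block on $C_\theta$ has well-defined \emph{components}.
The \emph{vacuum component} at a seam is the summand labelled $V$, evaluated on $\Omega\otimes\Omega$.
By \eqref{eqn: average}, averaging $\Sew_\theta b$ over one angle extracts the vacuum component of $b$ at that seam.

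Let $F$ be a marked sphere whose discs are labelled $V$, apart from at most one pair labelled $M_i,M_{i'}$.
Then $\cB(F)$ is spanned by the matrix coefficient $\Psi_i(F)$ of a product of vertex operators on $M_i$, transformed to the given local coordinates.
This depends on a choice of logarithms, through a power of $e^{2\pi\ii h_i}$.
The block $\Psi(F):=\Psi_0(F)$ takes the value $1$ on vacuum vectors.

\begin{Theorem}[\cite{Huang97,Huang98}]\label{thm: genus zero}
Let $F$ be obtained by sewing two spheres along one pair of discs, all three being labelled as above.
For compatible choices of logarithms, the sewing of their blocks is $\lambda\Psi_i(F)$.
The scalar $\lambda$ is non-zero, independent of $i$, and continuous in the marked spheres.
\end{Theorem}

\begin{Lemma}\label{lem: seam}
Let a torus with discs labelled $V$ be obtained from a sphere $F$ by sewing along a seam $\alpha$.
There are $\kappa\ne0$ and $k\in\Z$ such that $\Sew\Psi_i(F)=\kappa\,e^{2\pi\ii kh_i}\tr_i^\alpha$ for all $i$.
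In a continuous family, $\kappa$ is continuous and the phases are constant.
\end{Lemma}
\begin{proof}
If $\alpha$ is a geodesic with its flat parametrization, this is the definition of $\tr_i^\alpha$.
Two disjoint isotopic seams cut the torus into two spheres.
Sewing along both, in either order, Theorem \ref{thm: genus zero} shows that the assertion passes from one seam to the other.
After shrinking the marked discs, any seam is joined to a geodesic by a finite chain of such steps.
Locally in a family, the chain can be chosen continuously.
\end{proof}

\subsection{Bounded amplitudes}

The next lemma is the form in which we use bounded insertions.
For three discs it bounds the insertion operators of nondegenerate annuli, as in \cite[\S4]{Tener}; see \cite{HT26} for arbitrary conformal nets.
We use the invariant bilinear pairings to regard functionals as vectors.

\begin{Lemma}\label{lem: bounded}
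The block $\Psi_i(F)$ is a vector in the Hilbert tensor product of the spaces attached to the discs of $F$, and it depends norm continuously on $F$.
\end{Lemma}
\begin{proof}
Its squared norm is the sewing of $F$ to its mirror image along all discs, which converges by Theorem \ref{thm: sewing}.
Enlarge the discs slightly to get $F^+$.
For $F'$ near $F$, the block $\Psi_i(F')$ is obtained from $\Psi_i(F^+)$ by applying the operator of an annulus in each slot.
These operators are locally uniformly bounded \cite{HT25}, and a fixed factor $r^{L_0}$ with $r<1$ can be split off from each.
Since the coefficients of $\Psi_i(F')$ are continuous, so is the vector.
\end{proof}

We will often contract Hilbert space tensors along legs which belong to distinct tensors.
By the Cauchy--Schwarz inequality, the norm of the result is at most the product of the norms.

\section{Networks of bounded amplitudes}\label{sec: networks}

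In this section we attach a tensor network to a tiled surface.
The main result is Proposition \ref{prop: erase}, which says that the network does not depend on how a disc is tiled.

\subsection{Tilings and twists}

\begin{Definition}
A \emph{tiling} $\cT$ of a Riemann surface $\Sigma$ is a locally finite graph with piecewise smooth edges, whose faces are embedded closed discs, with the following extra data.
Each vertex $p$ has a holomorphic coordinate $u_p$.
The discs $\{|u_p|\le2\}$ are disjoint, and meet the graph only in radial segments of the edges at $p$.
Each edge is surrounded by a strip which runs between the circles $|u_p|=1$ at its two ends.
The strips are disjoint and avoid the discs of the other vertices.
\end{Definition}

Given \emph{twists} $\theta_p\in\I$, sew $\Sigma$ to its mirror image $\overline\Sigma$ along $u_p$ and $\overline u_p$ with angle $\theta_p$, for every $p$.
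Call the result $C_\theta$, and call its seams \emph{waists}.
There is a homeomorphism $C_0\to C_\theta$ which is the identity except on the collars $1\le|u_p|\le2$ of $\overline\Sigma$, where it is a linear shear.
The strip of an edge doubles to an annulus in $C_0$.
The image of this annulus in $C_\theta$ depends only on the twists at the two ends of the edge.
Cut $C_\theta$ along its core circle, and cap both sides using its uniformizing coordinate, chosen positive at the midpoint of the edge in $\Sigma$.

Each face $f$ now gives a marked sphere $F_f$ with one disc, or \emph{leg}, for each of its edges.
We set
\[
T_f(\theta)=\Psi(F_f)\in H^{\otimes\partial f}.
\]
This is a continuous function of the twists at the vertices of $f$.
For a finite union of faces $U$, let $N_U$ be the contraction of the $T_f$ along the edges interior to $U$.
We write $N$ when $U$ is all of a compact $\Sigma$; then $N(\theta)\in\cB(C_\theta)$.

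To insert a bulk field $\varphi\in M_i\otimes\overline M_i$ at a point $z$ of $f$, mark the disc $z+\epsilon u$ and its mirror image on $F_f$, and evaluate $\Psi_i$ on $\epsilon^{-\Delta}\varphi$.
We denote the result by $T_f(\varphi)$.
At $\theta=0$, exchanging the sheets is a symmetry of $F_f$.
We choose the logarithms so that $\Psi_i$, with vacuum vectors on the legs, is then a positive form on $M_i$, and extend this choice continuously in $\theta$.

For tilings of the plane, these constructions commute with translations and dilations.
They also commute with the antilinear operation $\rho$ which reflects $z\mapsto\overline z$, negates all twists, and applies $\Theta$ to each leg.

\begin{Lemma}\label{lem: one hole}
Let $U$ be the disc obtained by gluing the faces at a vertex $p$ along the edges at $p$.
Let $F_U$ be the marked sphere of $U$, regarded as a single face, with the two discs at $p$ marked in addition.
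Then $F_U$ does not depend on $\theta_p$, and
\[
N_U=\kappa_p(\theta)\sum_is_i\Sew_{\theta_p}\Psi_i(F_U).
\]
Here $\kappa_p$ is a continuous, nowhere vanishing function of the twists at the vertices of $U$.
\end{Lemma}
\begin{proof}
Contracting all edges at $p$ but one gives a non-zero multiple of a sphere block, by Theorem \ref{thm: genus zero}.
The last edge produces a torus.
By Lemma \ref{lem: seam}, $N_U$ is a non-zero multiple of $\tr_0^\alpha$, where $\alpha$ is the last seam.
The waist $\beta$ at $p$ has intersection number $\pm1$ with $\alpha$, so $\tr^\alpha_0=\sum_iS_{0i}\tr_i^\beta$.
Applying Lemma \ref{lem: seam} to $\beta$ gives the formula, up to phases $e^{2\pi\ii kh_i}$ which do not depend on $\theta$.
At $\theta=0$ the torus is rectangular with axes $\alpha$ and $\beta$.
With vacuum vectors on the legs, both $\tr_i^\beta$ and $\Sew_0\Psi_i(F_U)$ are then positive, so the phases equal $1$.
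\end{proof}

\begin{Lemma}\label{lem: nonzero}
If $\Sigma$ is a sphere, the vacuum component of $N(0)$ at all waists is non-zero.
\end{Lemma}
\begin{proof}
Choose a spanning tree of the graph.
The remaining edges form a spanning tree of the dual graph, so contracting them gives a non-zero multiple of a sphere block.
Let $p$ be a leaf of the tree.
Contracting its edge gives a torus, and the waist at $p$ meets no other uncontracted edge.
As in Lemma \ref{lem: one hole}, the vacuum component at this waist is a non-zero multiple of a sphere block, because $S_{00}\ne0$.
We remove $p$ from the tree and repeat.
At the last vertex the waist separates a sphere, and Theorem \ref{thm: genus zero} applies.
\end{proof}

\subsection{Weights}

The factors $\kappa_p$ come from the conformal anomaly.
We cancel them with a product of local weights.

\begin{Definition}
Order the vertices.
Let $\theta_{\le p}$ be obtained from $\theta$ by setting the twists after $p$ to zero, and let $\theta_{<p}$ be obtained by also setting $\theta_p=0$.
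Put
\[
w_p=\kappa_p(\theta_{<p})/\kappa_p(\theta_{\le p}),\qquad w=w_\cT=\prod_pw_p.
\]
In the plane we use the lexicographic order and its image under $\rho$, and take for $w_p$ the continuous geometric mean of the two results.
On a flat torus we define $w_p$ by lifting the faces at $p$ to the plane.
\end{Definition}

Thus $w_p$ depends only on the faces at $p$ and their twists, and $w_p=1$ when $\theta_p=0$.
In the plane, the weights are compatible with translations, dilations and $\rho$.
There $w$ is an infinite product, and in each identity we discard the factors common to both sides.
We write $\theta_U$ for the twists at the interior vertices of $U$.

\begin{Lemma}\label{lem: horizontal}
The function $w\kappa_p$ does not depend on $\theta_p$.
For every finite union of faces $U$ we have $wN_U=\Sew_{\theta_U}b_U$, where $b_U$ does not depend on $\theta_U$.
\end{Lemma}
\begin{proof}
Suppose first that $\Sigma$ is a sphere, and write $N(\theta)=\Sew_\theta b(\theta)$.
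By Lemma \ref{lem: one hole} and Theorem \ref{thm: sewing}, $b(\theta)/\kappa_p(\theta)$ does not depend on $\theta_p$.
Turning on the twists one at a time gives $w(\theta)b(\theta)=b(0)$, for any order.
Since $b(0)\ne0$, the first assertion follows.
It involves only faces near $p$, and a finite part of a planar tiling extends to a tiling of the sphere.
Hence it holds in general.

Now write $wN_U=\Sew_{\theta_U}b_U$.
For an interior vertex $p$, Lemma \ref{lem: one hole} shows that $b_U/(w\kappa_p)$ does not depend on $\theta_p$, so neither does $b_U$.
\end{proof}

\subsection{Erasing and retiling}

Suppose that $U$ is a closed disc in the plane.
Let $\cT/U$ be the tiling obtained by erasing everything in the interior of $U$, and let $T_U$ be the tensor of the new face.

\begin{Proposition}\label{prop: erase}
There is a constant $m_U\ne0$, depending only on the tiling of $U$, with the following properties.
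\begin{enumerate}
\item We have $\int w_\cT N_U\,d\theta_U=m_U\,w_{\cT/U}\,T_U$.
\item If $U$ has one interior vertex $p$, and all interior edges end at $p$, then
\[
w_\cT N_U=m_U\,w_{\cT/U}\sum_is_i\Sew_{\theta_p}\Psi_i(F_U).
\]
\item Formula (1) remains true when one bulk field is inserted on both sides.
\end{enumerate}
\end{Proposition}
\begin{proof}
We may assume that $\cT$ tiles the sphere.
By Lemma \ref{lem: horizontal}, the integral in (1) is the vacuum component of $b_U$.
This is a block on the sphere $F_U$, so it equals $m\,T_U$ for some function $m$ of the remaining twists.
Contract with the faces outside $U$, and write $N'$ for the network of $\cT/U$.
We obtain $mN'=\Sew_\theta b'$, where $b'$ is the vacuum component of $b_\Sigma$ at the erased vertices.
On the other hand, $w_{\cT/U}N'=\Sew_\theta b''$.
The blocks $b'$ and $b''$ are constant, and they are non-zero by Lemma \ref{lem: nonzero}.
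Since sewing is injective, $m/w_{\cT/U}$ is a non-zero constant $m_U$.
Setting the remaining twists to zero shows that it depends only on $U$.

For (2), use Lemma \ref{lem: one hole}.
The coefficient $w_\cT\kappa_p$ does not depend on $\theta_p$, so it is determined by averaging, and (1) identifies it.

For (3), add a vertex $p$ at the insertion point and join it to two corners of its face.
By (2), the network with the insertion is a constant multiple of the component labelled $M_i$ at $p$ of the new network.
We now remove all other interior vertices, applying (1) only to discs which do not have $p$ in their interior.
To do so, cut $U$ into two discs along a path of edges through $p$, and erase one of them.
Inside the resulting face, draw two edges from $p$ to the ends of the path.
Then erase the disc bounded by these edges which contains the other vertices.
Now (2) applies.
Comparing the components labelled $M_i$ proves (3) up to a constant independent of $i$, and the case $\varphi=\Omega\otimes\Omega$ shows that this constant is $m_U$.
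\end{proof}

By (1), replacing one tiling of a disc by another multiplies the averaged network by a non-zero constant.
This constant does not depend on anything outside the disc.
We call such a replacement a \emph{move}.

We will also need to cut along a closed curve.
Let $R$ be a cyclic chain of faces, consecutive ones sharing an edge, whose union is an annulus.
Let $\alpha\subset\Sigma$ be an analytic core curve which avoids the vertex discs and the strips of $\partial R$.
Cutting $\Sigma$ along $\alpha$ and capping gives a tiling $\cT^\alpha$ in which $R$ is replaced by two faces.
Let $F_\pm$ be their marked spheres, with the caps and their mirror images marked.

\begin{Lemma}\label{lem: ring}
There are constants $k_i$ with $k_0=1$, and a nowhere vanishing function $\kappa(\theta)$, such that
\[
N_R=\kappa\sum_ik_i\Sew\big(\Psi_i(F_+)\otimes\Psi_{i'}(F_-)\big),
\]
where the sewing is along $\alpha$ and its mirror image $\overline\alpha$.
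If $\Sigma$ is the plane, then $w_\cT\kappa$ is a constant multiple of $w_{\cT^\alpha}$.
\end{Lemma}
\begin{proof}
The block $N_R$ lives on a torus, on which $\alpha$ and $\overline\alpha$ are disjoint and isotopic.
We expand along $\alpha$ as in Lemma \ref{lem: one hole}, and cut along $\overline\alpha$ using Theorem \ref{thm: genus zero}.
For the last assertion, complete the tiling to a sphere, and let $N^\alpha$ be the network of $\cT^\alpha$.
The component of $w_\cT N$ labelled $V$ along $\alpha$ and $\overline\alpha$ is $w_\cT\kappa N^\alpha$.
Both this and $w_{\cT^\alpha}N^\alpha$ are sewings of constant blocks, and the latter is non-zero.
\end{proof}

\subsection{The correlation functions of the diagonal theory}\label{sec: correlators}

The \emph{standard tiling} $\cT_0$ has as faces the unit squares centered at the points of $\Z^2\subset\C$.
Its coordinates are $u_p=10(z-p)$ and its strips have width $1/100$.
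Let $E$ be a rectangular torus with a fine tiling similar to $\cT_0$, and let the points $z_j$ lie in distinct faces.

\begin{Definition}\label{def: correlators}
The correlation functions of the diagonal CFT are
\[
\Big\langle\prod_j\varphi_j(z_j)\Big\rangle_E=\int wN(\varphi_1,\dots,\varphi_m)\,d\theta\Big/\int wN\,d\theta .
\]
\end{Definition}

This is Cardy's prescription \cite{Cardy,FFFS} in analytic form.
Indeed, put a vertex at each $z_j$.
Then $N(0)$ is the amplitude of the perforated torus with the boundary condition labelled $V$ on every hole.
By Proposition \ref{prop: erase}(2) and Lemma \ref{lem: horizontal}, the numerator is proportional to its component with $\varphi_j$ at $z_j$ and the vacuum at all other holes, divided by the corresponding factors $s_i$.
The quotient is unchanged by moves on discs which contain at most one of the points.
In particular, the moves of Section \ref{sec: moves} show that it is unchanged when the mesh is divided by $L$.

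\begin{Proposition}\label{prop: torus}
The denominator in Definition \ref{def: correlators} is non-zero.
If $\varphi_j=a_j\otimes\overline b_j\in V\otimes\overline V$, then
\[
\Big\langle\prod_j\varphi_j(z_j)\Big\rangle_E=\frac{\sum_i\tr_i(a_1,\dots,a_m)\overline{\tr_i(b_1,\dots,b_m)}}{\sum_i|\tr_i(1)|^2}.
\]
\end{Proposition}
\begin{proof}
These insertions only add discs labelled $V$, so the preceding lemmas apply to them.
By Lemma \ref{lem: horizontal}, $\int wN$ is the vacuum component of $N(0)$ at all waists.
Apply Lemma \ref{lem: ring} to a row of faces with core $\alpha$.
The labels along $\alpha$ and $\overline\alpha$ are conjugate, so Lemma \ref{lem: seam} gives $\int wN=\sum_ic_i\tr_i^\alpha\overline{\tr_i^\alpha}$.
Moreover $c_0\ne0$, by Lemma \ref{lem: nonzero} applied to $\cT^\alpha$.
A column of faces likewise gives $\sum_ic'_i\tr_i^\beta\overline{\tr_i^\beta}$.
As $S$ is unitary, comparing the two expressions gives $c_i\overline{S}_{i0}=\overline{S}_{i0}c_0'$.
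Hence all $c_i$ are equal.
\end{proof}

\section{The renormalization map}\label{sec: RG}

\subsection{Polymer activities}

We work with the standard tiling of the plane or of a large rectangular torus.
To keep track of observables, we allow coefficients in the algebra $\C[\epsilon_1,\dots,\epsilon_m]/(\epsilon_j^2)$.
We give it the $\ell^1$ norm in which a monomial of degree $k$ has norm $\eta^k$, for some $\eta>0$.

\begin{Definition}
A \emph{polymer} is a finite non-empty set $X$ of closed faces with connected union.
We write $|X|$ for the number of faces, and $\partial X$ for the set of edges between $X$ and its complement.
An \emph{activity} $K$ assigns to each polymer an $L^2$ function $K(X)$ of the twists at the vertices of $X$, with values in $H^{\otimes\partial X}$.
We put
\[
\norm{K}_A=\sup_f\sum_{X\ni f}A^{|X|}\norm{K(X)}.
\]
On a torus, the \emph{partition function} is
\[
Z(K)=\sum_{\{X_j\}}\int w\,\Big\langle\bigotimes_jK(X_j)\otimes\bigotimes_{f\notin\bigcup X_j}T_f\Big\rangle\,d\theta .
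\]
The sum is over families of polymers which are disjoint as closed sets, and the brackets denote contraction of all legs.
\end{Definition}

On the plane, let $\mathcal{K}$ be the Banach space of translation invariant scalar activities with finite norm $\norm{\cdot}_A$.
Let $\mathcal{O}$ be the Banach space of scalar activities supported on polymers which contain the face at $0$.

\begin{Theorem}\label{thm: RG}
There are constants $A,\varepsilon_0,C_0>0$ and $\gamma\ne0$, and an analytic map $\cR$ defined for $\norm{K}_A\le\varepsilon_0$, with $\cR0=0$.
It takes activities on the plane to activities on the plane, and activities on $\C/L\Lambda$ to activities on $\C/\Lambda$ for all sufficiently large rectangular $\Lambda$.
It has the following properties.
\begin{enumerate}
\item $\norm{\cR K-\cR K'}_{2A}\le C_0\norm{K-K'}_A$.
\item $Z(K)=\gamma^{|\Z^2/\Lambda|}Z(\cR K)$.
\item $\cR K(X')$ depends only on the $K(X)$ with $X\subset LX'$. If $X'$ lifts to the plane, it is given by the planar formula. The map $\cR$ commutes with $\rho$, and takes translation by $Lx$ to translation by $x$.
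\item The derivative $\cL$ of $\cR$ at $0$ is compact on $\mathcal{K}$ and on $\mathcal{O}$.
\end{enumerate}
\end{Theorem}

We give the proof in Section \ref{sec: moves}, after recalling a standard tree bound (compare \cite{KP}).

\begin{Lemma}\label{lem: tree}
Let each element $x$ of a countable set have a weight $\zeta_x\ge0$ and a polymer $Y_x$.
Suppose that
\[
a:=\sup_f\sum_{x\,:\,f\in Y_x}\zeta_x\,e^{9|Y_x|}\le1.
\]
Then for each face $f$, the sum of $\prod\zeta_x$ over finite subsets for which $\bigcup Y_x$ is connected and contains $f$ is at most $a$.
\end{Lemma}
\begin{proof}
Each such subset carries a tree in which adjacent polymers touch and the root contains $f$.
Let $a_k$ be the supremum over $f$ of the sum over such trees of depth at most $k$.
A polymer which touches $Y_x$ contains one of at most $9|Y_x|$ faces.
Hence $a_{k+1}\le\sup_f\sum_{f\in Y_x}\zeta_x\exp(9|Y_x|a_k)$, and $a_k\le a$ by induction.
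\end{proof}

\subsection{Construction of the map}\label{sec: moves}

We call $\cT_0$ the fine tiling and $L\cT_0$ the coarse tiling.
Since $L$ is odd, every coarse vertex is a fine vertex.
Three kinds of move take the first tiling to the second.
\begin{itemize}
\item[(a)] Take the square of side $200$ centered at a coarse vertex $P$. Replace its interior by $P$, with its coarse coordinate, and eight edges from $P$ to the corners and the midpoints of the sides.
\item[(b)] Suppose that (a) has been done at both ends of a coarse edge $PP'$. Take the hexagon spanned by $P$, $P'$ and the four corners of the two squares which face each other. Replace its interior by the coarse edge.
\item[(c)] If (b) has been done on all four sides of a coarse face, erase the interior of that face.
\end{itemize}
Moves of the same kind take place in discs with disjoint interiors.
Let $\gamma$ be the product of the constants of one move (a), one horizontal and one vertical move (b), and one move (c).

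\begin{proof}[Proof of Theorem \ref{thm: RG}]
To each polymer $X$ we assign a set $Y(X)$ of coarse faces.
If $|X|>100$, take all coarse faces which contain a face of $X$.
If $|X|\le100$, we call $X$ \emph{small}.
In that case we choose one face of $X$ and take the single coarse face containing it, and we average uniformly over this choice.
For a set $Y$ of coarse faces, let $Y^+$ consist of all coarse faces which touch $Y$.

A walk with at most $2|X|$ steps visits every face of $X$, and any $L$ consecutive steps stay in a $3\times3$ coarse block.
Therefore
\begin{equation}\label{eqn: shrink}
|Y(X)^{++}|\le49(1+2|X|/L)\le49+|X|/4.
\end{equation}

Fix a term of $Z(K)$, together with the choices, and let $Y=\bigcup_jY(X_j)$.
Perform (a) at each coarse vertex which is not a corner of a face of $Y$, and then every move (b) and (c) which is possible.
The discs used have sup-distance more than $300$ from $Y$, while the polymers lie within distance $100$ of $Y$.
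So Proposition \ref{prop: erase} applies to each move.
The resulting mixed tiling agrees with the coarse tiling outside $Y^+$.

For each component $X'$ of $Y^{++}$ we form a tensor as follows.
Contract all tensors inside $X'$.
Multiply by the weights of the mixed tiling at its vertices in $Y^+\cap X'$, and divide by the coarse weights at the coarse vertices there.
Divide by the constants of the omitted moves in $X'$.
Finally, integrate over the twists at the fine vertices which remain.
The result depends only on the polymers in $X'$ and on the twists at the coarse vertices of $X'$.

We define $\cR K$ by summing these tensors over all disjoint families and choices with $Y^{++}=X'$, and dilating by $1/L$.
Families belonging to disjoint $X'$ are automatically disjoint.
This gives (2).
The moves and the choices are local and symmetric, which gives (3).

Only finitely many kinds of faces and weights occur in the mixed tilings.
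Also, disjoint polymers have no twist in common.
Hence the tensor attached to $X'$ has norm at most $b^{|X'|}\prod_j\norm{K(X_j)}$, for a constant $b\ge1$.
Choose $A\ge1$ with $(2e^9Ab)^{1/4}\le A/2$.
We apply Lemma \ref{lem: tree} to the pairs consisting of a polymer $X$ and a choice.
Such a pair is given the polymer $Y(X)^{++}$, and the weight $(2Ab)^{|Y(X)^{++}|}\norm{K(X)}$ times the probability of the choice.
If $Y(X)^{++}$ contains a given coarse face, then $X$ contains one of $25L^2$ given fine faces.
By \eqref{eqn: shrink},
\begin{equation}\label{eqn: RG bound}
\norm{\cR K}_{2A}\le25L^2(2e^9Ab)^{49}\norm{K}_{A/2}
\end{equation}
whenever the right side is at most $1$.
Thus $\cR$ is a convergent sum of multilinear maps near $0$.
Cauchy's estimate on a smaller ball gives (1).

By \eqref{eqn: RG bound}, polymers with $|X|>n$ contribute $O(2^{-n})$ to the norm of $\cL$.
In $\mathcal{O}$ there are finitely many polymers with $|X|\le n$, and in $\mathcal{K}$ there are finitely many up to translation.
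For each of them, $\cL$ integrates over all twists of $X$ and contracts all of its legs against a bounded Hilbert space valued kernel.
This operator is Hilbert--Schmidt, and (4) follows.
\end{proof}

\subsection{Fields as perturbations}

Let $U$ and $X_*$ be the $3\times3$ and $5\times5$ blocks centered at $0$.
For a bulk field $\varphi$ inserted at $0$, define $O_\varphi\in\mathcal{O}$, supported on $X_*$, by
\[
O_\varphi(X_*)=m_U\,\frac{w_{\cT_0/U}}{w_{\cT_0}}\,\Big\langle T_U(\varphi)\otimes\bigotimes_{f\in X_*\setminus U}T_f\Big\rangle .
\]
Here the brackets contract the edges interior to $X_*$.

\begin{Proposition}\label{prop: eigen}
We have $\cL O_\varphi=L^{-\Delta}O_\varphi$.
Let $K=\sum_j\epsilon_jO_{\varphi_j}$ on a torus, where the summands are translated to well separated lattice points $z_j$.
Then the coefficient of $\epsilon_1\cdots\epsilon_m$ in $Z(K)/Z(0)$ is $\langle\prod_j\varphi_j(z_j)\rangle$.
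\end{Proposition}
\begin{proof}
By Proposition \ref{prop: erase}(3), after integration over the twists we may replace $O_\varphi$ by the ordinary network on $X_*$ with $\varphi$ inserted.
This gives the second assertion.

In computing $\cL O_\varphi$, the set $Y$ is the central coarse face, so $Y^+=LU$ and $Y^{++}=LX_*$.
Apply Proposition \ref{prop: erase}(3) to the mixed tiling of $LU$.
The omitted moves take this tiling to the coarse tiling of $LU$.
Hence its constant, divided by the constants of those moves, is $m_U$.
We obtain the formula for $O_\varphi$ on the coarse lattice.
Dilating by $1/L$ multiplies the insertion by $L^{-\Delta}$.
\end{proof}

Next we show that insertions at a single point reach every direction which has to be tuned.
Let $f_0$ be the face centered at $3\ii$.
For $\xi\in\bigoplus_iM_i\otimes\overline M_i$, let $B_\xi$ be the activity which equals $T_{f_0}(\xi)$ on the polymer $\{f_0\}$ and vanishes otherwise.
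Let $B^{\mathrm{per}}_\xi$ be the sum of its translates under $L\Z^2$.
Then $\cL B_\xi\in\mathcal{O}$ and $\cL B_\xi^{\mathrm{per}}\in\mathcal{K}$.

\begin{Proposition}\label{prop: span}
Let $\Pi$ and $\Pi'$ be spectral projections of $\cL$ on $\mathcal{K}$ and $\mathcal{O}$, each for a finite set of non-zero eigenvalues.
Then the maps $\xi\mapsto\Pi\cL B_\xi^{\mathrm{per}}$ and $\xi\mapsto\Pi'\cL B_\xi$ are onto $\Ran\Pi$ and $\Ran\Pi'$.
\end{Proposition}
\begin{proof}
Let $B$ be supported on one small polymer $X$, and consider a term of $\cL B$.
After a translation, $Y$ is the central coarse face.
The ring of fine faces at sup-distance $400$ from $0$ surrounds $X$, and no move touches it.
Let $U_1$ be the disc formed by this ring and its inside.
Apply Lemma \ref{lem: ring}, with the cap of $F_+$ centered at $3\ii$, and integrate over the twists inside $U_1$.
The part of the network in $U_1$ becomes
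\[
w_{\cT_0/U_1}\sum_i\Psi_i(F_+)(\xi_i),
\]
where $\xi_i\in H_i\otimes\overline H_i$ by Lemma \ref{lem: bounded}, and $\xi_i$ does not depend on the remaining twists.
If the $\xi_i$ have finite energy, then by Proposition \ref{prop: erase}(3) the same expression arises from some $B_\xi$.
By Lemma \ref{lem: bounded} again, our term of $\cL B$ is a norm limit of activities $\cL B_\xi$.

Now let $B$ in $\mathcal{O}$ be supported on finitely many polymers.
By \eqref{eqn: shrink}, $\cL^kB$ is supported on small polymers for all large $k$.
These contain the face at $0$, so $\cL^{k+1}B$ lies in the closure of $\{\cL B_\xi\}$.
Such $B$ are dense, and $\cL$ is invertible on the finite-dimensional space $\Ran\Pi'$.
Hence the vectors $\Pi'\cL^{k+1}B$ span $\Ran\Pi'$, for finitely many $B$ and one large $k$.
This proves the assertion for $\mathcal{O}$.
Summing over translates gives the same proof for $\mathcal{K}$.
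\end{proof}

\section{Finite models and their scaling limits}\label{sec: finite}

\subsection{Hermitian vertex models}

A twisted hole on a line of reflection would spoil the positivity of the inner product on that line.
We therefore modify the tiling, so that certain lines contain only small untwisted holes.

Fix $0<r<1/100$.
In each face of $\cT_0$ centered on a line $\operatorname{Im}z\in L\Z$, put a vertex at the center with coordinate $(z-p)/r$, and join it to the four corners.
Each vertical edge crossing such a line is now a diagonal of a quadrilateral.
\emph{Flip} it, that is, replace it by the horizontal diagonal.
We call the resulting tiling $\cT_r$.
We \emph{freeze} the twists at the new vertices at $0$, so that their weights equal $1$.

Given $\xi\in\bigoplus_iM_i\otimes\overline M_i$, we use the tensor $T_{f_0}+T_{f_0}(\xi)$ on $f_0$ and its translates under $L\Z^2$.
On the mirror images of these faces we use the image of this tensor under $\rho$.
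All other faces carry $T_f$.

We now \emph{truncate}.
Project every leg onto $V_{\le n_0}$, divide $\I$ into $n_0$ equal intervals, and replace each twist, in the tensors and in the weights, by the midpoint of its interval.
By Lemma \ref{lem: bounded}, this changes each tensor by at most $\delta$ and multiplies each weight by a function within $\delta$ of $1$, where $\delta\to0$ as $n_0\to\infty$.
This holds for fixed $r$, uniformly for $\xi$ in a bounded subset of a finite-dimensional space.

\begin{Lemma}\label{lem: Hermitian}
The truncated network is a Hermitian vertex model, with one site for each point of $L\Z^2$.
Replacing the tensor on one translate of $f_0$ by the truncation of $T_{f_0}(\xi')$ defines a local observable.
\end{Lemma}
\begin{proof}
Use an orthonormal basis of $V_{\le n_0}$ fixed by $\Theta$, so that contraction is summation over a common index.
Divide each strip between consecutive lines $\operatorname{Im}z\in L\Z$ into cells which are translates of one another under $L\Z$.
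The lines consist of edges and frozen vertices, and no weight involves twists from two different strips.
A vertical label is the list of basis vectors on the $L$ edges which a cell has on one line.
A horizontal label records the basis vectors on the edges between two neighbouring cells, and the discretized twists used by both.
Summing over the other variables of a cell gives $W$.

The transfer matrix is the network of one strip.
Since truncation commutes with $\rho$, this network is invariant under $\rho$ followed by translation by $\ii L$.
That symmetry exchanges the two boundary lines and conjugates all coefficients.
\end{proof}

\begin{Proposition}\label{prop: initial}
Let $\xi$ range over a sufficiently small ball in a finite-dimensional space.
For small $r$, and then large $n_0$, the partition function of the vertex model is a non-zero constant multiple of $Z(K_{-1})$.
Here $K_{-1}$ is a locally defined activity, continuous in $\xi$ and invariant under $\rho$ and $L\Z^2$, and
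\[
K_{-1}=B_\xi^{\mathrm{per}}+\rho B_\xi^{\mathrm{per}}+o(1).
\]
Adding $\epsilon$ times the observable of $\xi'$ adds $\epsilon\,(B_{\xi'}+o(1)|\xi'|)$ to $K_{-1}$, supported on polymers containing $f_0$.
The terms $o(1)$ tend to zero in $\norm{\cdot}_A$, uniformly in $\xi$, as $n_0\to\infty$ and then $r\to0$.
\end{Proposition}
\begin{proof}
First suppose that there is no truncation.
Undoing a flip is a move.
After all flips are undone, Proposition \ref{prop: erase}(2) at $\theta_p=0$ merges the four triangles in a square $f$, and gives it the tensor
\[
T_f^r=\sum_is_i\Sew_0\Psi_i(F_f).
\]
In discs of the fixed radius $1/10$, this sewing inserts $(10r)^{2L_0}$.
Since $h_i>0$ for $i\ne0$, Lemma \ref{lem: bounded} shows that $T_f^r\to T_f$ uniformly as $r\to0$.
We obtain the standard network, in which some faces carry $T_f+\delta'_f$.
Here $\delta_f'$ is $T_f^r-T_f$, or $T_{f_0}(\xi)$, or the image of the latter under $\rho$.
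Expand the product, and group the faces carrying $\delta'_f$ into polymers.
The faces carrying $\xi$ are isolated, so Lemma \ref{lem: tree} gives the asserted form of $K_{-1}$.

In the truncated model we first expand in the errors of the tensors and weights.
For a given set of errors, let $Y$ be the set of unit squares which meet a face involved in one of them.
We proceed as in the proof of Theorem \ref{thm: RG}.
Undo every flip whose quadrilateral avoids $Y$, and merge triangles wherever both adjacent flips have been undone.
Outside $Y^{++}$, expand in the $\delta'_f$ as before.
Each component of the union of $Y^{++}$ and the faces carrying $\delta'_f$ becomes a polymer.
It absorbs the ratio of weights and the constants of the omitted moves.

An error affects a bounded number of squares, and so it costs a factor $C(r)\delta$.
A face carrying $\delta'_f$ costs its norm.
By Lemma \ref{lem: tree} and Cauchy's estimate, truncation changes $K_{-1}$ by at most $C'(r)\delta$.
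The same estimates apply to the derivative with respect to the tensor on one face.
\end{proof}

\subsection{Tuning}

We use the following form of the stable manifold theorem.

\begin{Lemma}\label{lem: Perron}
Let $\cL$ be a compact operator on a Banach space with no spectrum on the circle of radius $\mu<1$.
Let $\Pi$ be its spectral projection for the outside of that circle.
There is a constant $C$ with the following property.
Suppose that the maps $g_t$, $t\ge0$, are $\varepsilon$-Lipschitz on the ball of radius $R\le\infty$, that $C\varepsilon\le1$, and that $\norm{g_t(0)}\le b\mu^t$.
If $s\in\ker\Pi$ and $C(\norm{s}+b)\le R$, there is a unique solution of
\[
x_{t+1}=\cL x_t+g_t(x_t),\qquad(1-\Pi)x_0=s,\qquad\norm{x_t}\le C(\norm{s}+b)\mu^t.
\]
The map $\psi(s)=\Pi x_0$ is $C\varepsilon$-Lipschitz, and $\norm{\psi(0)}\le Cb$.
\end{Lemma}
\begin{proof}
The solutions are the fixed points of
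\[
x_t\mapsto\cL^ts+\sum_{k<t}\cL^{t-1-k}(1-\Pi)g_k(x_k)-\sum_{k\ge t}\cL^{t-1-k}\Pi g_k(x_k).
\]
For the norm $\sup_t\mu^{-t}\norm{x_t}$, the spectral gap makes both sums bounded linear functions of the sequence $(g_k(x_k))$.
So this map is a contraction, and the estimates follow by taking $t=0$.
\end{proof}

Fix $\mu<L^{-D-\sigma}$ such that $\cL$ has no spectrum of modulus $\mu$ on $\mathcal{K}$ or $\mathcal{O}$.
Let $\Pi$ and $\Pi'$ be the corresponding projections.
On the plane put $K_t=\cR^{t+1}K_{-1}\in\mathcal{K}$.
For the observable of $\xi'$, let $O_t\in\mathcal{O}$ be the coefficient of $\epsilon$ after the same number of steps.

\begin{Proposition}\label{prop: tuning}
We can choose $r$, $n_0$ and $\xi$ so that $\norm{K_t}_A\le\frac18\varepsilon_0\mu^t$ for all $t\ge0$, and so that the following holds.
For every bulk field $\varphi$ there is an observable with
\[
\norm{O_t-L^{-t\Delta}O_\varphi}_A\le C_\varphi\,\mu^t .
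\]
\end{Proposition}
\begin{proof}
Apply Lemma \ref{lem: Perron} on $\mathcal{K}$, with $g_t=\cR-\cL$ and $b=0$.
On a ball of radius $R$ we have $\varepsilon=O(R)$, so $\psi(s)=o(\norm{s})$.
By uniqueness, $\psi$ commutes with $\rho$.
We must solve
\begin{equation}\label{eqn: tune}
\Pi K_0=\psi\big((1-\Pi)K_0\big),
\end{equation}
and both sides lie in the $\rho$-fixed part of $\Ran\Pi$.

By Proposition \ref{prop: span}, there is a finite-dimensional real space $\cF$ which is mapped isomorphically onto that fixed part by $J\xi=\Pi\cL(B_\xi^{\mathrm{per}}+\rho B_\xi^{\mathrm{per}})$.
There is also a finite-dimensional complex space $\cF'$ which is mapped isomorphically onto $\Ran\Pi'$ by $J'\xi'=\Pi'\cL B_{\xi'}$.

By Proposition \ref{prop: initial}, equation \eqref{eqn: tune} has the form $J\xi=o(|\xi|)+o(1)$, with a continuous right side.
Choose a small ball in $\cF$, then $r$ small, and then $n_0$ large.
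Brouwer's theorem gives a solution $\xi$ in the ball.
Thus $\norm{K_t}_A\le\varepsilon_1\mu^t$, where $\varepsilon_1$ can be made as small as we wish.

Let $\cL_t$ be the derivative of $\cR$ at $K_t$, acting on $\mathcal{O}$.
Then $O_{t+1}=\cL_tO_t$ and $\norm{\cL_t-\cL}=O(\varepsilon_1\mu^t)$.
By Proposition \ref{prop: eigen}, the difference $x_t=O_t-L^{-t\Delta}O_\varphi$ satisfies
\[
x_{t+1}=\cL x_t+(\cL_t-\cL)(x_t+L^{-t\Delta}O_\varphi).
\]
Lemma \ref{lem: Perron} applies with $R=\infty$ and $\varepsilon=O(\varepsilon_1)$, and gives a map $\psi'$.
It remains to solve $\Pi'x_0=\psi'((1-\Pi')x_0)$ for $\xi'\in\cF'$.
By Proposition \ref{prop: initial}, $O_0-\cL B_{\xi'}$ is a linear function of $\xi'$ whose norm is as small as we wish.
So the equation sets $J'\xi'$ equal to a function of $\xi'$ with small Lipschitz constant, and this constant does not depend on $\varphi$.
The contraction principle gives a solution.
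\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take the model and the observables of Proposition \ref{prop: tuning}, and index the sites by $\Z^2$.
The model is Hermitian by Lemma \ref{lem: Hermitian}.

Let $d$ be the least sup-distance between distinct points of $\{z_1,\dots,z_m\}+\Lambda$, or of $\Lambda$ if $m=0$.
Multiplying $\Lambda$ and the $z_j$ by a power of $L$ only shifts $n$ and rescales both sides equally.
We may therefore assume that $\Lambda$ and the $z_j$ lie in $\Z^2$, and that $d$ is as large as we like.

On $\Z^2/L^n\Lambda$, add $\epsilon_jW_{\varphi_j}$ to the weight at $L^nz_j$.
Represent this model as in Proposition \ref{prop: initial}, apply $\cR$ a total of $t+1$ times, and replace $\epsilon_j$ by $L^{t\Delta_j}\epsilon_j$.
This gives an activity $\mathbf{K}_t$ on $\C/L^{n-t}\Lambda$.
Let $\mathbf{E}_t=\sum_j\epsilon_jO_{\varphi_j}$, with the summands placed at $L^{n-t}z_j$.
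Choose the parameter $\eta$ so small that $\norm{\mathbf{E}_t}_A\le\varepsilon_0/2$ and that the first application of $\cR$ is defined.
By Proposition \ref{prop: eigen}, one application of $\cR$, followed by the rescaling of the $\epsilon_j$, takes $\mathbf{E}_t$ to $\mathbf{E}_{t+1}$.
We claim that
\begin{equation}\label{eqn: shadow}
\norm{\mathbf{K}_t-\mathbf{E}_t}_A\le\tfrac12\varepsilon_0L^{-t\sigma},\qquad0\le t\le n.
\end{equation}
This also ensures, inductively, that $\mathbf{K}_t$ is defined.

First consider the polymers which fit in a square of side $dL^{n-t}/3$.
Such a polymer lifts to the plane and contains at most one of the points.
By Theorem \ref{thm: RG}(3), on these polymers $\mathbf{K}_t-\mathbf{E}_t$ agrees with
\[
K_t+\sum_j\epsilon_j\big(L^{t\Delta_j}O_t^{(j)}-O_{\varphi_j}\big),
\]
where $O_t^{(j)}$ belongs to $W_{\varphi_j}$ and each summand is suitably translated.
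We have $\mu L^D<L^{-\sigma}$.
By Proposition \ref{prop: tuning}, this part has norm at most $\frac14\varepsilon_0L^{-t\sigma}$, after decreasing $\eta$ if necessary.

Every other polymer has more than $d/3$ faces.
Passing from $\norm{\cdot}_{2A}$ to $\norm{\cdot}_A$ therefore gains a factor $2^{-d/3}$.
The rescaling of the $\epsilon_j$ costs at most $L^{mD}$.
By Theorem \ref{thm: RG}(1), these polymers contribute at most $2^{-d/3}C_0\varepsilon_0$ when $t=0$, and at most
\[
2^{-d/3}L^{mD}C_0\norm{\mathbf{K}_{t-1}-\mathbf{E}_{t-1}}_A
\]
when $t>0$.
For $d$ large, induction bounds this by $\frac14\varepsilon_0L^{-t\sigma}$, which proves \eqref{eqn: shadow}.

At $t=n$ we are on the fixed torus $\C/\Lambda$, where $Z$ is a continuous polynomial in the activity.
Hence $Z(\mathbf{K}_n)=Z(\mathbf{E}_n)+O(L^{-n\sigma})$.
The constant term of $Z(\mathbf{E}_n)$ is non-zero by Proposition \ref{prop: torus}.
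By Theorem \ref{thm: RG}(2), the partition function of the vertex model is therefore non-zero for large $n$.
Now divide the coefficient of $\epsilon_1\cdots\epsilon_m$ by the constant term.
For $\mathbf{K}_n$ this gives the left side of the theorem, and for $\mathbf{E}_n$ it gives the right side, by Proposition \ref{prop: eigen}.
\end{proof}

\section{Examples and applications}\label{sec: examples}

For the following VOAs, strong rationality and the unitarity of all irreducible modules were known before \cite{OAI}; see \cite{DongLin} and the references there.

\begin{Corollary}
The diagonal CFT of each of the following VOAs is the scaling limit of a Hermitian vertex model, in the sense of Theorem \ref{thm: main}:
\begin{itemize}
\item the WZW model of any simple Lie algebra at any positive integral level,
\item any unitary Virasoro minimal model,
\item the VOA of any positive definite even lattice,
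\item the Moonshine VOA $V^\natural$.
\end{itemize}
\end{Corollary}

For $V^\natural$, every bulk field lies in $V^\natural\otimes\overline{V^\natural}$, so Proposition \ref{prop: torus} gives all of the limiting correlation functions explicitly.
In general, taking $D\ge2$ includes the stress-energy tensor, whose expectation on the torus is a logarithmic derivative of $\sum_i|\tr_i(1)|^2$.
Thus every irreducible module is visible in the limit.

The proof uses no integrability and no free field realization.
It would be interesting to decide whether the weights can be taken nonnegative, and to extend the construction to theories which are not diagonal.

\begin{thebibliography}{CCGH25}

\bibitem[BR22]{BR} E.~M. Brehm and I.~Runkel, Lattice models from CFT on surfaces with holes I: torus partition function via two lattice cells, \emph{J. Phys. A} 55 (2022).

\bibitem[BY90]{BY} D.~Brydges and H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, \emph{Comm. Math. Phys.} 129 (1990).

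\bibitem[Car89]{Cardy} J.~L. Cardy, Boundary conditions, fusion rules and the Verlinde formula, \emph{Nuclear Phys. B} 324 (1989).

\bibitem[CHI15]{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov, Conformal invariance of spin correlations in the planar Ising model, \emph{Ann. of Math.} 181 (2015).

\bibitem[CCGH25]{CCGH} G.~Cheng, L.~Chen, Z.-C. Gu and L.-Y. Hung, Precision reconstruction of rational conformal field theory from exact fixed-point tensor network, \emph{Phys. Rev. X} 15 (2025).

\bibitem[DGT24]{DGT} C.~Damiolini, A.~Gibney and N.~Tarasca, On factorization and vector bundles of conformal blocks from vertex algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem[DLM00]{DLM} C.~Dong, H.~Li and G.~Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem[DL14]{DongLin} C.~Dong and X.~Lin, Unitary vertex operator algebras, \emph{J. Algebra} 397 (2014).

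\bibitem[DLN15]{DLN} C.~Dong, X.~Lin and S.-H. Ng, Congruence property in conformal field theory, \emph{Algebra Number Theory} 9 (2015).

\bibitem[FFFS02]{FFFS} G.~Felder, J.~Fr\"ohlich, J.~Fuchs and C.~Schweigert, Correlation functions and boundary conditions in rational conformal field theory and three-dimensional topology, \emph{Compositio Math.} 131 (2002).

\bibitem[GMT17]{GMT} A.~Giuliani, V.~Mastropietro and F.~L. Toninelli, Height fluctuations in interacting dimers, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem[Gui20]{Gui24} B.~Gui, Convergence of sewing conformal blocks, arXiv:2011.07450.

\bibitem[Gui23]{Gui23} B.~Gui, Geometric positivity of the fusion products of unitary vertex operator algebra modules, arXiv:2306.11856.

\bibitem[HT25]{HT25} A.~G. Henriques and J.~E. Tener, Integrating positive energy representations of the Virasoro algebra, arXiv:2506.08684.

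\bibitem[HT26]{HT26} A.~G. Henriques and J.~E. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.

\bibitem[Hua97]{Huang97} Y.-Z. Huang, \emph{Two-dimensional conformal geometry and vertex operator algebras}, Birkh\"auser, 1997.

\bibitem[Hua98]{Huang98} Y.-Z. Huang, Genus-zero modular functors and intertwining operator algebras, \emph{Internat. J. Math.} 9 (1998).

\bibitem[Hua08]{Huang08} Y.-Z. Huang, Vertex operator algebras and the Verlinde conjecture, \emph{Commun. Contemp. Math.} 10 (2008).

\bibitem[Jon17]{Jones} V.~F.~R. Jones, Some unitary representations of Thompson's groups $F$ and $T$, \emph{J. Comb. Algebra} 1 (2017).

\bibitem[KR22]{KR} T.~Kennedy and S.~Rychkov, Tensor RG approach to high-temperature fixed point, \emph{J. Stat. Phys.} 187 (2022).

\bibitem[Ken01]{Kenyon} R.~Kenyon, Dominos and the Gaussian free field, \emph{Ann. Probab.} 29 (2001).

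\bibitem[KS16]{KS} R.~K\"onig and V.~B. Scholz, Matrix product approximations to multipoint functions in two-dimensional conformal field theory, \emph{Phys. Rev. Lett.} 117 (2016).

\bibitem[KP86]{KP} R.~Koteck\'y and D.~Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986).

\bibitem[MTW18]{MTW} V.~Morinelli, Y.~Tanimoto and M.~Weiner, Conformal covariance and the split property, \emph{Comm. Math. Phys.} 357 (2018).

\bibitem[Ope26]{OAI} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OS23]{OS} T.~J. Osborne and A.~Stottmeister, Conformal field theory from lattice fermions, \emph{Comm. Math. Phys.} 398 (2023).

\bibitem[SZW18]{ZW} M.~Shokrian Zini and Z.~Wang, Conformal field theories as scaling limit of anyonic chains, \emph{Comm. Math. Phys.} 363 (2018).

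\bibitem[Sop23]{Sop} N.~Sopenko, Chiral topologically ordered states on a lattice from vertex operator algebras, preprint, 2023.

\bibitem[Sym83]{Sym} K.~Symanzik, Continuum limit and improved action in lattice theories I, \emph{Nuclear Phys. B} 226 (1983).

\bibitem[Ten19]{Tener} J.~E. Tener, Representation theory in chiral conformal field theory: from fields to observables, \emph{Selecta Math.} 25 (2019).

\bibitem[Zhu96]{Zhu} Y.~Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} 9 (1996).

\end{thebibliography}

\end{document}
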